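\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}

\title[Rational curves through points of elliptic K3 surfaces]{Rational curves through the points of elliptic K3 surfaces over finite fields}
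\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bogomolov asked whether every point of a K3 surface over $\overline{\F}_p$ lies on a rational curve. Bogomolov and Tschinkel proved this for Kummer surfaces. We prove it, in every characteristic, for all K3 surfaces with two elliptic fibrations of which at least one is non-isotrivial. More precisely, every finite set of points in an explicit dense open subset lies on one irreducible rational curve. We deduce a positive answer for all supersingular K3 surfaces, including those of Artin invariant ten, which are not known to be uniruled in general. The proof shows that the rational multisections of a fibration generate a group of infinite rank, and then applies a sieve for primitive points over function fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be a prime number, let $k=\overline{\F}_p$, and let $X$ be a K3 surface over $k$. Unless $X$ is supersingular, its rational curves do not move in families. But $X(k)$ is countable, so these curves could still pass through every point. Bogomolov asked whether they always do; see \cite{BT05}. In that paper, Bogomolov and Tschinkel gave a positive answer for Kummer surfaces in odd characteristic. They also showed that any finite set of points off the exceptional curves lies on an irreducible rational curve. Their argument takes place on an abelian variety, where they cover the $k$-points by images of a curve under endomorphisms. Much is now known about the existence of infinitely many rational curves on K3 surfaces \cite{BT00,Tayou,CGL}, but these results do not place a curve through a prescribed point. As far as we know, the question has been answered only for quotients of abelian surfaces and for uniruled surfaces, and hence for surfaces dominated by these. By a recent theorem of Zou \cite{Zou}, the uniruled case includes all supersingular K3 surfaces of Artin invariant at most nine.

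In this paper we answer the question for K3 surfaces with two elliptic fibrations, provided that they are not both isotrivial. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a K3 surface over $k$ with two distinct elliptic fibrations $\pi_1,\pi_2\colon X\to\PP^1$, and suppose that $\pi_2$ is non-isotrivial. Then every finite set of $k$-points lying on smooth fibers of $\pi_1$ is contained in an irreducible rational curve. In particular, every point of $X(k)$ lies on a rational curve.
\end{theorem}

The fibrations need not have sections, and there is no hypothesis on $p$, on the Mordell--Weil ranks, or on $\Aut(X)$.

\begin{remark}
Theorem \ref{main} applies to every smooth surface of tridegree $(2,2,2)$ in $(\PP^1)^3$ for which two of the projections to $\PP^1$ are elliptic and one of those two has a nodal fiber. This is a dense open condition in a family with $17$ moduli. By comparison, polarized Kummer surfaces have $3$ moduli.
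\end{remark}

\begin{remark}
A singular fiber of $\pi_1$ is a connected union of rational curves, and it meets every horizontal curve. So under the hypotheses of Theorem \ref{main}, any two points of $X(k)$ are joined by a chain of rational curves. This holds even if $X$ has finite height, in which case $X$ is not uniruled.
\end{remark}

Supersingular K3 surfaces are conjectured to be unirational. This is known for $p=2$ \cite{RS} and for Artin invariant at most nine \cite{Zou}. In odd characteristic it is open for Artin invariant ten, which is the general case. We obtain the following consequence of the conjecture without any restriction.

\begin{corollary}\label{ss}
Let $X$ be a supersingular K3 surface over $k$. Then every point of $X(k)$ lies on a rational curve. Moreover, $X$ has a dense open subset in which every finite set of $k$-points lies on an irreducible rational curve.
\end{corollary}

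\begin{remark}
We do not answer Bogomolov's question for K3 surfaces with at most one elliptic fibration, or for those of finite height all of whose elliptic fibrations are isotrivial. We also have no uniform bound on the degrees of our curves, so Corollary \ref{ss} does not prove uniruledness.
\end{remark}

We now describe the proof. Fiberwise multiplication on an elliptic fibration takes rational curves to rational curves, as in \cite{BT00}. Let $x$ lie on a smooth fiber $\Gamma$ of $\pi_1$. We look for a point $x'\in\Gamma$ such that $x$ is a multiple of $x'$ on $\Gamma$, while on its $\pi_2$-fiber $x'$ is a multiple of a point of a fixed rational curve. The second condition asks, roughly, that a given point of an elliptic curve over a function field generate the group of points of a reduction. This is the problem of primitive points. Hooley's method \cite{Hooley} was adapted to it by Gupta and Murty \cite{GM86}, and over function fields by Hall and Voloch \cite{HV}. For non-isotrivial curves that method treats subgroups of large rank, but not a single point.

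We cannot use such a subgroup directly, because the fiberwise sum of two rational multisections need not be rational. Instead, we keep many independent rational multisections as candidates. A large prime can obstruct only a bounded number of them, and only a bounded number of large primes divide the order of a reduction. Hence some candidate survives (Theorem \ref{sieve}). The use of several candidates goes back to work of Gupta and Murty on primitive roots \cite{GM84}. To obtain the candidates, we prove that the rational multisections of $\pi_2$ generate a group of infinite rank (Proposition \ref{infinite}). This step uses $\pi_1$ a second time.

\subsection*{Notations and conventions}
\begin{enumerate}
\item Throughout, $k=\overline{\F}_p$. A \emph{rational curve} is an integral curve of geometric genus zero. The letter $\ell$ denotes a prime, which may equal $p$.
\item An \emph{elliptic fibration} is a morphism to $\PP^1$ whose generic fiber is a smooth geometrically connected curve of genus one. Two fibrations are \emph{distinct} if their fiber classes are not proportional. Each is then nonconstant on the smooth fibers of the other. On a K3 surface there are no multiple fibers, so all components of singular fibers are rational curves.
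\item \emph{Non-isotrivial} means that the $j$-invariant is not in $k$.
\item For an elliptic curve $J$, we write $J[n]$ for the group of geometric $n$-torsion points. Points are \emph{independent} if they are linearly independent over $\Z$. Every $k$-point of an elliptic curve over $k$ has finite order.
\end{enumerate}

\section{Galois action on division points}\label{kummer}
The goal of this section is an openness statement in Kummer theory (Proposition \ref{open}). The argument is that of Bashmakov and Ribet \cite{Ribet}. We include it because we also need the prime $p$.

\begin{notation}\label{nota}
Let $B$ be a smooth projective connected curve over $k$, let $K=k(B)$, and let $G=\Aut(\Kb/K)$. Let $J$ be a non-isotrivial elliptic curve over $K$. Put $T_\ell=\varprojlim J[\ell^n]$ and $T=\prod_\ell T_\ell$. The module $T_p$ has rank one. Let $H$ be the kernel of the action of $G$ on $T$, and let $H'\subset H$ be the closed subgroup generated by the commutators $[G,H]$.

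When the data are defined over $\F_q$, we put $K_q=\F_q(B)$ and $G_q=\Aut(\Kb/K_q)$. By the Weil pairing, $H$ is also the kernel of the action of $G_q$ on $T$.

A \emph{division system} of $P\in J(K)$ is a family $(P_n)_{n\ge1}$ in $J(\Kb)$ with $P_1=P$ and $mP_{mn}=P_n$. The map
$$\kappa_P\colon H\to T,\qquad h\mapsto (hP_n-P_n)_n,$$
is a homomorphism that does not depend on the division system. It is $G_q$-equivariant if $P\in J(K_q)$.
\end{notation}

We use two known results. Part (1) is due to Igusa \cite{Igusa59,Igusa68}; see also \cite[Ch.~12]{KM}. Part (2) combines the Lang--N\'eron theorem with a theorem of Ghioca \cite{Ghioca}.

\begin{theorem}\label{known}
In the setting of Notation \ref{nota}, the following hold.
\begin{enumerate}
\item The image of $G$ in $\Aut(T)$ is an open subgroup of $\Z_p^\times\times\prod_{\ell\ne p}\SL_2(\Z_\ell)$.
\item The groups $J(K)$ and $J(K_q^{\mathrm{perf}})$ are finitely generated, where $K_q^{\mathrm{perf}}$ is the perfect closure of $K_q$.
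\end{enumerate}
\end{theorem}

\begin{proposition}\label{open}
Let $P_1,\dots,P_r\in J(K)$ be independent, and let $\kappa=(\kappa_{P_i})_i\colon H\to T^r$. Then $\kappa(H')$ is open in $T^r$.
\end{proposition}

\begin{proof}
Choose $\F_q$ over which all the data are defined. We first find a homothety in the image of $G_q$. Let $z_0\in\widehat\Z^\times$ have component $q$ at every $\ell\neq p$, and a component of infinite order at $p$. If $\Phi\in G_q$ lifts the Frobenius of $\F_q$, then $z_0^{-1}\Phi^2$ has determinant one on $T_\ell$ for all $\ell\ne p$. By Theorem \ref{known}(1), some positive power of it lies in the image of $G$. So some positive power $z$ of $z_0$ lies in the image of $G_q$. The element $z_\ell-1\in\Z_\ell$ is nonzero for all $\ell$ and is a unit for almost all $\ell$. Since $z$ is central, $z_\ell-1$ kills $H^1(G_q/H,J[\ell^n])$. The Kummer sequence for $J(\Kb)$ and inflation--restriction now give, for $P\in J(K_q)$,
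\begin{equation}\label{sah}
\kappa_P\equiv0\pmod{\ell^n}\quad\Longrightarrow\quad (z_\ell-1)P=0\ \text{ in } J(K_q^{\mathrm{perf}})/\ell^n.
\end{equation}

The closed subgroup $\kappa(H)$ is the product of its projections $W_\ell\subset T_\ell^r$, which are $G$-stable $\Z_\ell$-submodules. Suppose that $W_\ell$ is not open. The representation $T_\ell\otimes\Q$ is absolutely irreducible, so there is a nonzero $(a_i)\in\Z_\ell^r$ such that $\sum a_i\kappa_{P_i}$ has zero component in $T_\ell$. By \eqref{sah}, the element $(z_\ell-1)\sum a_iP_i$ vanishes in $J(K_q^{\mathrm{perf}})\otimes\Z_\ell$. This contradicts the independence of the $P_i$.

For almost all $\ell$, the representation $J[\ell]$ is absolutely irreducible, $z_\ell-1$ is a unit, and the $P_i$ are linearly independent in $J(K_q^{\mathrm{perf}})/\ell$. For these $\ell$, the same argument modulo $\ell$ and Nakayama's lemma give $W_\ell=T_\ell^r$.

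Finally, $\kappa(H')$ contains $(\sigma-1)W_\ell$ for every $\sigma\in G$. For each $\ell$ we can choose $\sigma$ with $\sigma-1$ injective on $T_\ell$. For almost all $\ell$ we can choose $\sigma$ acting as $-1$ on $T_\ell$. The proposition follows.
\end{proof}

\begin{corollary}\label{orbit}
Let $\Lambda\subset J(K)$ be a free subgroup. There is a constant $c>0$ with the following property. If $\gamma\in J(\Kb)$ has order $n$ in $J(\Kb)/\Lambda$ and $p\nmid n$, then the $G$-orbit of $\gamma$ has at least $cn^2$ elements.
\end{corollary}

\begin{proof}
Let $P_1,\dots,P_r$ be a basis of $\Lambda$ and write $n\gamma=\sum a_iP_i$. Put $m=\gcd(n,a_1,\dots,a_r)$ and $n'=n/m$. Then $n'\gamma=P+\tau$, where $P=\sum(a_i/m)P_i$ and $\tau$ has order exactly $m$. The $\SL_2(\Z/m)$-orbit of $\tau$ has at least $m^2/2$ elements. By Theorem \ref{known}(1), the $G$-orbit of $n'\gamma$ therefore has at least $c_1m^2$ elements, with $c_1>0$ independent of $\gamma$.

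The group $H$ fixes $n'\gamma$ and translates $\gamma$ by $\kappa_P\bmod n'$. The map $T^r\to T/n'T$ given by $(a_i/m)_i$ is surjective. By Proposition \ref{open}, the $H$-orbit of $\gamma$ has at least $c_2n'^2$ elements, where $c_2^{-1}=[T^r:\kappa(H)]$. We can take $c=c_1c_2$.
\end{proof}

\section{Rational multisections}\label{multi}
In this section we show that the rational multisections of $\pi_2$ generate a group of infinite rank. We begin with the multiplication maps.

\begin{construction}\label{maps}
Let $\pi\colon X\to\PP^1$ be an elliptic fibration on a K3 surface over $k$. Let $X_\eta$ be its generic fiber over $k(t)$, let $J$ be the Jacobian of $X_\eta$, and let $X^\circ$ be the union of the smooth fibers. Fix an ample divisor $D$, of degree $e$ on the fibers. For a point $y$ of a smooth fiber $E$ and for $a\in\Z$, put
$$\gamma(y)=[ey-D|_E]\in\mathrm{Pic}^0(E),\qquad \varphi_a(y)=y+a\gamma(y)\in E.$$
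This defines a finite morphism $\gamma\colon X_\eta\to J$ of degree $e^2$ and morphisms $\varphi_a\colon X^\circ\to X^\circ$ over $\PP^1$. If $E$ is given an origin $o$ with $\gamma(o)=0$, then $\varphi_a$ acts on $E$ as multiplication by $1+ae$.

A \emph{rational multisection} is a rational curve $C\subset X$ that dominates $\PP^1$. For such a curve, the closure $\varphi_a(C)$ of the image of $C\cap X^\circ$ is again a rational multisection. The generic point of $C$ gives a set of conjugate points $c\in X_\eta(\overline{k(t)})$. We call $C$ \emph{torsion} if the points $\gamma(c)$ are torsion. We let $\mathcal R(\pi)\subset J(\overline{k(t)})$ be the set of all the points $\gamma(c)$ obtained from rational multisections.
\end{construction}

The next result says that a group of finite rank contains no points of large degree with a rational field of definition. For torsion points it reduces to the growth of the genus of modular curves. The general case is a Riemann--Hurwitz count of the same kind.

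\begin{proposition}\label{bounded}
Let $J$ be a non-isotrivial elliptic curve over $K=k(t)$. Let $\Sigma\subset J(K^{\mathrm{sep}})$ generate a group of finite rank, and suppose that $K(\gamma)$ has genus zero for all $\gamma\in\Sigma$. Then the degrees $[K(\gamma):K]$, for $\gamma\in\Sigma$, are bounded.
\end{proposition}

\begin{proof}
Choose $m\in\{3,4\}$ prime to $p$ and put $L=K(J[m])$. Then $J$ is semistable over $L$. Let $\Lambda$ be the group generated by a maximal independent subset of $\Sigma$. Let $K_0/K$ be a finite Galois extension that contains $L$ and over which $\Lambda$ is defined. Let $n(\gamma)$ be the order of $\gamma\in\Sigma$ modulo $\Lambda$. We have $[K(\gamma):K]\le[K_0:K]\,n(\gamma)^2$, so it is enough to bound $n(\gamma)$.

A separable point of order $p^a$ on $J$ forces $j(J)\in K^{p^a}$. So $J(K^{\mathrm{sep}})[p^\infty]$ is killed by some $p^{a_0}$. If $\gamma'\in J(K^{\mathrm{sep}})$ has $p$-power order modulo $\Lambda$, then $p^{a_0}\gamma'$ is fixed by the Galois group of $K_0$. It thus lies in the saturation of $\Lambda$ in the finitely generated group $J(K_0)$. This bounds the $p$-part of $n(\gamma)$. By L\"uroth's theorem we may replace $\Sigma$ by a fixed multiple of itself, and so assume that every $n(\gamma)$ is prime to $p$.

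Fix $\gamma\in\Sigma$. Put $n=n(\gamma)$ and $M=K(\gamma)$, and let $\Omega$ be the set of conjugates of $\gamma$ over $K$. The implied constants below do not depend on $\gamma$. By Corollary \ref{orbit},
\begin{equation}\label{lower}
[M:K]=|\Omega|\gg n^2.
\end{equation}
The set $\Omega$ lies in a union of at most $[K_0:K]$ cosets $\gamma'+J[n]$ with $n\gamma'\in J(K_0)$. For a place $v$ of $K$ with inertia group $I_v$, the places of $M$ above $v$ correspond to the $I_v$-orbits in $\Omega$. The ramification index of a place is the size of its orbit. We make two estimates.

\smallskip\noindent
\textit{Poles of $j$.} Let $v$ be a pole of $j=j(J)$, and let $w$ be a place of $K_0$ above it. Over $K_{0,w}$ the curve $J$ is a Tate curve, with parameter $\mathfrak q$. A coset $\gamma'+J[n]$ consists of the $n$-th roots of the elements $u\mathfrak q^i$, $0\le i<n$, for some $u\in K_{0,w}^\times$. The number of inertia orbits in this coset is
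$$\sum_{i=0}^{n-1}\gcd\bigl(n,w(u)+i\,w(\mathfrak q)\bigr)\le\sum_{d\mid n}d\cdot\frac{w(\mathfrak q)\,n}{d}=O(n^{3/2}).$$
Hence $j$ has $O(n^{3/2})$ distinct poles on $M$.

\smallskip\noindent
\textit{Additive places.} Let $v$ be one of the finitely many places of bad reduction of $J$ over $K$. The place of $M$ given by $\gamma'\in\Omega$ is additive exactly when some $g\in I_v$ fixes $\gamma'$ and is not unipotent on the Tate modules $T_\ell$, $\ell\ne p$. For such a $g$ we have $\det(g-1)\in\{1,2,3,4\}$, independently of $\ell$. So $g$ fixes at most four points in each coset of $J[n]$, and $O(1)$ points of $\Omega$.

Since $J$ is semistable over $K_0$, every point of $\Omega$ is defined over the tame extension of $K_{0,w}$ of degree $n$. Therefore a subgroup of $I_v$ of index $O(n)$ acts trivially on $\Omega$, and there are only $O(n)$ permutations $g$ to consider. It follows that the ramification indices over $K$ of the additive places of $M$ have sum $O(n)$.

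\smallskip
For a finite separable extension $M'$ of $K$, put
$$\chi(M')=2g(M')-2+\#\{\text{poles of $j$ on $M'$}\}.$$
For a further separable extension $M''/M'$, the Riemann--Hurwitz formula reads
$$\chi(M'')=[M'':M']\,\chi(M')+R(M''/M'),\qquad R(M''/M')\ge0.$$
Here $R$ is the degree of the different, less its tame part over the poles of $j$. The curve with function field $L$ dominates the modular curve $X(m)$, which has at least four cusps. So $\chi(L)\ge2$, and \eqref{lower} gives $\chi(LM)\ge2[LM:L]\gg n^2$.

On the other hand, $LM/M$ is unramified at the good places of $M$ and tame at the multiplicative ones. Only the additive places contribute to $R(LM/M)$. At a place of $M$ of ramification index $\epsilon$ over $v$, the discriminant exponent of $LM/M$ is at most $\epsilon$ times that of $L/K$ at $v$. So $R(LM/M)=O(n)$. As $M$ has genus zero, $\chi(M)=O(n^{3/2})$. Hence $\chi(LM)=O(n^{3/2})$. Comparing the two estimates for $\chi(LM)$ bounds $n$.
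\end{proof}

\begin{lemma}\label{growth}
Let $\pi$ and $\pi'$ be distinct elliptic fibrations on $X$, and let $C$ be a rational multisection of $\pi$ that is not torsion. Then $\pi'$ has rational multisections of unbounded degree and bounded inseparable degree.
\end{lemma}

\begin{proof}
We use Construction \ref{maps} for $\pi$. Let $\nu\colon\PP^1\to C$ be the normalization, and let $f_a\colon\PP^1\to\PP^1$ be the morphism extending $\pi'\circ\varphi_a\circ\nu$. All the $f_a$ are defined over one finite field. The points $c+a\gamma(c)$ of $X_\eta$ are pairwise distinct, and $\pi'$ is nonconstant on $X_\eta$. So each morphism occurs only finitely often among the $f_a$. Over a finite field there are finitely many morphisms of bounded degree, and therefore $\deg f_a\to\infty$ as $a\to\infty$. The map $\PP^1\to\varphi_a(C)$ has degree at most $\deg(\pi|_C)$. Thus the degree of $\pi'$ on $\varphi_a(C)$ also tends to infinity.

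Choose $a_0$ with $f_{a_0}$ nonconstant, and a point $z\in\PP^1(k)$ with $\nu(z)\in X^\circ$. Let $d$ be the ramification index of $f_{a_0}$ at $z$. The restriction of $\gamma\circ\nu$ to $\mathrm{Spec}\,\mathcal O_z/\mathfrak m_z^{d+1}$ has finite order $N$, because it is defined over a finite ring. If $a\equiv a_0\pmod N$, then $f_a$ and $f_{a_0}$ agree on this subscheme. So $f_a$ has ramification index $d$ at $z$, and its inseparable degree is at most $d$. The curves $\varphi_a(C)$ for these $a$ have the required properties.
\end{proof}

\begin{lemma}\label{nontorsion}
Under the hypotheses of Theorem \ref{main}, the fibration $\pi_1$ has a rational multisection that is not torsion.
\end{lemma}

\begin{proof}
By a theorem of Tayou \cite{Tayou}, a K3 surface with a non-isotrivial elliptic fibration, over an algebraically closed field of any characteristic, contains infinitely many rational curves. Only finitely many of them are vertical for a given elliptic fibration.

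A non-isotrivial fibration has only finitely many torsion rational multisections. Indeed, if $\gamma(c)$ has order $np^a$ with $p\nmid n$, then the normalization of the multisection dominates both $X_1(n)$ and the Igusa curve of level $p^a$. The genera of these curves tend to infinity with $n$ and $a$ \cite{Igusa68,KM}. This proves the lemma when $\pi_1$ is non-isotrivial. It also shows that $\pi_2$ always has a rational multisection that is not torsion.

By Lemma \ref{growth}, the fibration $\pi_1$ then has rational multisections of unbounded degree. If $\pi_1$ is isotrivial, all torsion points of its Jacobian are defined over one finite extension of $k(t)$, so its torsion multisections have bounded degree. The lemma follows in this case too.
\end{proof}

\begin{proposition}\label{infinite}
Under the hypotheses of Theorem \ref{main}, the set $\mathcal R(\pi_2)$ contains infinitely many independent points.
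\end{proposition}

\begin{proof}
By Lemmas \ref{nontorsion} and \ref{growth}, there is a subset $\Sigma\subset\mathcal R(\pi_2)$ whose elements have unbounded degree and bounded inseparable degree over $k(t)$. For $b$ large, these points are all separable over $K=k(t^{1/p^b})$, and their degrees over $K$ are still unbounded. Each field $K(\gamma)$ is purely inseparable over a subfield of the function field of a rational curve, so it has genus zero. By Proposition \ref{bounded}, the set $\Sigma$ generates a group of infinite rank.
\end{proof}

\section{A sieve for primitive points}\label{sievesec}
In this section we prove the arithmetic statement that produces the point $x'$ of the introduction. We return to Notation \ref{nota}. An integer is \emph{prime to} a set of primes if no prime of the set divides it.

\begin{theorem}\label{sieve}
Suppose that $J$ is semistable over $B$ and has good reduction over a nonempty open subset $U\subset B$. Let $\xi\colon B\to\Gamma$ be a nonconstant morphism to an elliptic curve over $k$. Let $\gamma_1,\dots,\gamma_r\in J(K)$ be independent, and let $\delta_1,\dots,\delta_r\in J(K)$ be independent. Then there is a finite set of primes $S_0$ with the following property. For any disjoint finite sets of primes $S\supset S_0$ and $S'$, there is a point $b\in U(k)$ such that
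\begin{enumerate}
\item[(a)] the orders of $\xi(b),\delta_1(b),\dots,\delta_r(b)$ are prime to $S$;
\item[(b)] the orders of $\gamma_1(b),\dots,\gamma_r(b)$ are prime to $S'$;
\item[(c)] $\delta_i(b)$ is a multiple of $\gamma_i(b)$ for all but at most $144$ indices $i$.
\end{enumerate}
\end{theorem}

No independence between the $\gamma_i$ and the $\delta_i$ is assumed. What matters in (c) is that the bound does not depend on $r$.

We will use the Chebotarev theorem in the following form. Suppose that $U$ is defined over $\F_q$. Let $\mathcal G$ be a finite quotient of its arithmetic fundamental group, and let $\mathcal G^0$ be the image of the geometric fundamental group. For $Q=q^m$, let $\mathcal C$ be a subset of the coset of $\mathcal G^0$ in degree $m$, stable under conjugation by $\mathcal G^0$. Then
\begin{equation}\label{cheb}
\#\{b\in U(\F_Q):\mathrm{Frob}_b\in\mathcal C\}=\frac{|\mathcal C|}{|\mathcal G^0|}\,Q+O\bigl(|\mathcal C|\sqrt Q\bigr).
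\end{equation}
The implied constant depends only on the cover. For tame covers it depends only on $U$. This follows by applying the Weil bound to the twists of the cover by the elements of $\mathcal C$. In the tame case, the genus and the number of punctures of each twist are $O(|\mathcal G^0|)$.

We also need the function field form of a counting lemma of Gupta and Murty \cite{GM86}; compare \cite{HV}.

\begin{lemma}\label{small}
Let $P_1,\dots,P_s\in J(K)$ be independent. For $Y\ge1$, the number of $b\in U(k)$ such that $P_1(b),\dots,P_s(b)$ generate a group of order at most $Y$ is $O(Y^{1+2/s})$.
\end{lemma}

\begin{proof}
For such a $b$, the pigeonhole principle gives a nonzero point $P=\sum a_iP_i$ with $|a_i|\le Y^{1/s}$ and $P(b)=0$. There are $O(Y)$ such points $P$. Each of them meets the zero section in $O(\hat h(P)+1)=O(Y^{2/s})$ points, where $\hat h$ is the canonical height.
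\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}]
After shrinking $U$, we may assume that $J$ has ordinary reduction over $U$. The Galois action on division points of elements of $J(K)$ is then unramified over $U$. This includes division by powers of $p$, since the Verschiebung is \'etale. The same holds for $\xi\in\Gamma(K)$. Reduction at a point $b$ identifies the division points of a section with those of its value at $b$, compatibly with Frobenius.

Let $S_0$ contain $p$ and all primes up to $\max(5,2r+2)$. By Theorem \ref{known} and Proposition \ref{open}, we can enlarge $S_0$ so that, for $\ell\notin S_0$, the group $G$ acts on the $\ell$-division points of $\gamma_1,\dots,\gamma_r$ through the whole group
$$\mathcal G_\ell^0=(\F_\ell^2)^r\rtimes\SL_2(\F_\ell).$$
Fix $S$ and $S'$ as in the statement.

\smallskip\noindent
\textit{Step 1: the primes in $S$.} In this step, division systems are indexed by the integers whose prime factors lie in $S$. The map $\xi$ is surjective, and $\Gamma(k)$ has infinitely many points of order prime to $S$. So there is a point $b_0\in U(k)$ such that $\xi(b_0)$ has order prime to $S$. Choose $\F_q$ over which $b_0$ and all the data are defined, and let $g_0\in G_q$ be a Frobenius element at $b_0$. It fixes a division system of $\xi$, namely the one that reduces to points of order prime to $S$.

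Choose division systems of $\delta_1,\dots,\delta_r$. The element $g_0^m$ moves them by a vector in $\prod_{\ell\in S}T_\ell^r$, and this vector tends to zero as $m$ tends to zero in $\widehat\Z$. By Proposition \ref{open}, there are $m\ge1$ and $h\in H'$ such that $g=hg_0^m$ fixes these division systems. The group $G$ acts on the division points of $\xi$ by translations, so $H'$ acts trivially on them. Thus $g$ also fixes the division system of $\xi$. Replacing $q$ by $q^m$, we may assume that $g$ has degree one.

On the torsion of $J$ and of $\Gamma$, the element $g$ acts as a Frobenius at $b_0$, so it has finitely many fixed points. Choose $n\geq 1$ such that, for every $\ell\in S$, the fixed points of $\ell$-power order are killed by $\ell^{n-1}$. Let $\mathcal G_S$ be the finite quotient of $G_q$ that acts on the $\ell^n$-division points of $\xi,\delta_1,\dots,\delta_r$ for all $\ell\in S$.

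Suppose that $b\in U(\F_Q)$ and that $\mathrm{Frob}_b$ is conjugate to $g$ in $\mathcal G_S$. For $\ell\in S$, the group $J_b(\F_Q)$ then has no point of order $\ell^n$, and $\delta_i(b)\in\ell^nJ_b(\F_Q)$. Hence $\delta_i(b)$ has order prime to $\ell$. The same argument applies to $\xi(b)$. So $b$ satisfies (a).

From now on $Q=q^m$, where $m\to\infty$ and $m\equiv1\pmod{|\mathcal G_S|}$. The image of $g$ then lies in the coset of degree $m$.

\smallskip\noindent
\textit{Step 2: the other small primes.} For $b\in U(\F_Q)$ and $\ell\notin S$, we say that $\ell$ \emph{obstructs} $i$ at $b$ if $\gamma_i(b)$ does not generate $J_b(\F_Q)/\ell$. Write the action of $\mathrm{Frob}_b$ on the $\ell$-division points of the $\gamma_i$ as $(\tau_1,\dots,\tau_r;A)$, where $\tau_i\in\F_\ell^2$ and $A\in\GL_2(\F_\ell)$ has determinant $Q$. By Lang's theorem,
$$J_b(\F_Q)/\ell\simeq\F_\ell^2/(A-1)\F_\ell^2,\qquad\gamma_i(b)\mapsto\tau_i.$$
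There are $\ell(\ell^2-1)$ matrices of determinant $Q$, and at most $\ell^2+\ell$ of them have the eigenvalue $1$. So in the coset of $\mathcal G_\ell^0$ of degree $m$, the proportion of elements for which $\ell$ obstructs some index is at most
\begin{equation}\label{density}
\frac{1}{\ell-1}\cdot\frac r\ell+\frac1{\ell(\ell^2-1)}\le\frac{r+1}{\ell(\ell-1)}.
\end{equation}
The sum of these bounds over $\ell\notin S$ is at most $1/2$. Also, the proportion of elements for which $A-1$ is invertible is at least $1/2$.

The conditions at different primes are independent. Indeed, for $\ell\notin S$ the only simple quotient of $\mathcal G_\ell^0$ is $\PSL_2(\F_\ell)$, and $\ell\ge7$. By Dickson's classification, a nonabelian composition factor of a subgroup of $\GL_2(\Z/\ell'^n)$ is either $A_5$ or $\PSL_2(\F_{\ell'})$. So $\PSL_2(\F_\ell)$ is not a composition factor of $\mathcal G_S^0$, or of $\mathcal G_{\ell'}^0$ for $\ell'\ne\ell$. By Goursat's lemma, $G$ surjects onto $\mathcal G_S^0\times\prod\mathcal G_\ell^0$, for any finite product over primes outside $S$.

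Put $\eta=2^{-1-|S'|}/|\mathcal G_S^0|$, and fix an integer $z\ge4r/\eta$ larger than every prime in $S\cup S'$. By \eqref{cheb}, at least $\eta Q-O(\sqrt Q)$ points $b\in U(\F_Q)$ satisfy all of the following conditions:
\begin{enumerate}
\item[(i)] $\mathrm{Frob}_b$ is conjugate to $g$ in $\mathcal G_S$;
\item[(ii)] the order of $J_b(\F_Q)$ is prime to $S'$;
\item[(iii)] no prime $\ell\le z$ outside $S$ obstructs any index at $b$.
\end{enumerate}

\smallskip\noindent
\textit{Step 3: the middle range.} Put $y=Q^{1/9}$. Let $z<\ell\le y$ and fix $i$. The cover given by the $\ell$-division points of $\gamma_i$ is tame, since $J$ is semistable. Its geometric group has order less than $\ell^5$. By \eqref{density} with $r=1$ and by \eqref{cheb}, the number of $b$ at which $\ell$ obstructs $i$ is at most
$$\frac{2Q}{\ell(\ell-1)}+O(\ell^3\sqrt Q).$$
We discard all these points. Summing over $\ell$ and $i$, we discard at most
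$$2rQ/z+O(y^4\sqrt Q)\le\eta Q/2+O(Q^{17/18})$$
points.

\smallskip\noindent
\textit{Step 4: the large primes.} Suppose that $\ell>y$ and that $J_b(\F_Q)/\ell$ is not cyclic. Then $\mathrm{Frob}_b$ acts trivially on $J[\ell]$, so $\ell\mid Q-1$. There are at most nine such primes. For each of them, \eqref{cheb} with $|\mathcal C|=1$ shows that this happens for $O(Q/\ell^3+\sqrt Q)$ points $b$. We discard these $o(Q)$ points.

We also discard every $b$ at which some $17$ of the points $\gamma_i(b)$ generate a group of order at most $4Q/y$. By Lemma \ref{small}, the number of such $b$ is
$$O\bigl(Q^{\frac89\cdot\frac{19}{17}}\bigr)=O\bigl(Q^{152/153}\bigr).$$

For $Q$ large, some point $b$ from Step 2 has not been discarded. It satisfies (a) by (i), and (b) by (ii). Let $\ell\notin S$ obstruct some index at $b$. Then $\ell>y$, the group $J_b(\F_Q)/\ell$ has order $\ell$, and $\gamma_i(b)\in\ell J_b(\F_Q)$ for every index $i$ that $\ell$ obstructs. Since $|J_b(\F_Q)|\le4Q$, the group $\ell J_b(\F_Q)$ has order at most $4Q/y$. So $\ell$ obstructs at most $16$ indices. For $Q$ large we have $y^{10}>4Q$, so at most nine primes $\ell>y$ divide $|J_b(\F_Q)|$.

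Thus at most $144$ indices are obstructed. For any other index $i$, the group generated by $\gamma_i(b)$ contains the $\ell$-primary part of $J_b(\F_Q)$ for every $\ell\notin S$. By (a), it contains $\delta_i(b)$. This proves (c).
\end{proof}

\section{Rational curves through prescribed points}
We now combine Proposition \ref{infinite} with Theorem \ref{sieve}. For $\nu=1,2$, we write $e_\nu$, $\gamma^{(\nu)}$ and $\varphi_a^{(\nu)}$ for the objects that Construction \ref{maps} attaches to $\pi_\nu$. We write $X_\eta$ and $J$ for the generic fiber of $\pi_2$ and its Jacobian.

\begin{proof}[Proof of Theorem \ref{main}]
The last assertion follows from the first, because the components of the singular fibers of $\pi_1$ are rational curves.

Let $x_1,\dots,x_s$ be points on smooth fibers $\Gamma_1,\dots,\Gamma_s$ of $\pi_1$. These fibers need not be distinct. Give each $\Gamma_j$ an origin at which $\gamma^{(1)}$ vanishes. Since $\pi_2$ is nonconstant on $\Gamma_j$, the generic point of $\Gamma_j$ gives a point $\xi_j\in X_\eta(\overline{k(t)})$.

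Put $r=144s+1$. By Proposition \ref{infinite}, there are $r+s$ points $c_i\in X_\eta(\overline{k(t)})$, lying on rational multisections $C_i$ of $\pi_2$, such that the points $\gamma_i=\gamma^{(2)}(c_i)$ are independent. For each $j$, by omitting at most one index, we can arrange that $\gamma^{(2)}(\xi_j)$ is either torsion or outside the $\Q$-span of the remaining $\gamma_i$. We keep $r$ of the remaining indices and number them $1,\dots,r$. Put $\delta_{j,i}=[\xi_j-c_i]\in J(\overline{k(t)})$. Then
$$e_2\,\delta_{j,i}=\gamma^{(2)}(\xi_j)-\gamma_i,$$
so for each $j$ the points $\delta_{j,1},\dots,\delta_{j,r}$ are independent.

Let $k(B)$ be a finite extension of $k(t)$ over which all the $\xi_j$ and $c_i$ are defined and $J$ is semistable. We regard these points as nonconstant morphisms $\xi_j\colon B\to\Gamma_j$ and $c_i\colon B\to C_i$. Let $U\subset B$ be the open set lying over the smooth fibers of $\pi_2$. For each $j$, Theorem \ref{sieve} applies to the morphism $\xi_j-x_j$ and the points $\gamma_i$ and $\delta_{j,i}$. Let $S$ be a finite set that contains the $s$ resulting sets $S_0$ and all prime factors of
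$$N=e_1\prod_j\ord(x_j).$$

We choose $b_1,\dots,b_s\in U(k)$ one after another. To choose $b_j$, we apply Theorem \ref{sieve} with this set $S$, and with $S'$ the set of primes outside $S$ that divide the order of some $\gamma_i(b_{j'})$ with $j'<j$. Since $r>144s$, there is one index $i$ for which we can write
$$\delta_{j,i}(b_j)=a_j\,\gamma_i(b_j),\qquad a_j\in\Z,$$
for every $j$.

Let $n_j$ be the order of $\gamma_i(b_j)$. By (b), a prime outside $S$ divides at most one $n_j$. By (a), the $\ell$-part of $n_j$ divides $a_j$ for every $\ell\in S$. So the congruences $a\equiv a_j\pmod{n_j}$ have a common solution $a$. For this $a$,
$$\varphi^{(2)}_a\bigl(c_i(b_j)\bigr)=c_i(b_j)+\delta_{j,i}(b_j)=\xi_j(b_j).$$
Hence the rational curve $R=\varphi^{(2)}_a(C_i)$ contains all the points $x_j'=\xi_j(b_j)\in\Gamma_j$. It meets a smooth fiber of $\pi_1$, so it is a multisection of $\pi_1$.

By (a), the order of $x_j'-x_j$ is prime to $N$. Choose an integer $n\equiv1\pmod N$ that is divisible by all these orders, and write $n=1+a'e_1$. Then, on $\Gamma_j$,
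$$\varphi^{(1)}_{a'}(x_j')=nx_j'=nx_j=x_j.$$
So the irreducible rational curve $\varphi^{(1)}_{a'}(R)$ contains $x_1,\dots,x_s$.
\end{proof}

\section{Supersingular K3 surfaces}
In this section we deduce Corollary \ref{ss}. A K3 surface $X$ is supersingular if it has Picard number $22$. Its Artin invariant is the integer $\sigma\in\{1,\dots,10\}$ such that $\NS(X)$ has discriminant $-p^{2\sigma}$. We use the following known results.

\begin{theorem}[\cite{RS}; {\cite[Theorems A and B]{Zou}}]\label{uni}
A supersingular K3 surface is unirational if $p=2$, if $\sigma\le9$, or if it has an elliptic fibration with supersingular geometric generic fiber.
\end{theorem}

It remains to exclude the other isotrivial fibrations. For Jacobian fibrations in Artin invariant nine, this is also discussed in \cite{Zou}.

\begin{lemma}\label{iso}
Let $p$ be odd. A supersingular K3 surface has no isotrivial elliptic fibration with ordinary fibers.
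\end{lemma}

\begin{proof}
Suppose that there is one, with smooth fiber $E$. Its Jacobian is again a K3 surface of Picard number $22$. It is birational to $(E\times C)/A$, where $A\subset\Aut(E,0)$ and $C\to\PP^1$ is a Galois cover with group $A$. Hence $H^2_{\mathrm{crys}}(E\times C)^A[1/p]$ is spanned by divisor classes, and all its slopes equal one.

Since $E$ is ordinary and $p$ is odd, $A$ is cyclic of order dividing $p-1$. So its isotypic components in crystalline cohomology are $F$-crystals. Let $\psi$ be the character of $A$ on $H^0(E,\Omega^1)$, lifted to $\Z_p^\times$. The slope one part of $H^1_{\mathrm{crys}}(E)$ has character $\psi$. The two-form on the Jacobian pulls back to a nonzero invariant form on $E\times C$. So $\psi^{-1}$ occurs in $H^0(C,\Omega^1)$. Frobenius kills this space, and therefore the $\psi^{-1}$-component of $H^1_{\mathrm{crys}}(C)$ has a positive slope. This gives a slope greater than one in $H^2_{\mathrm{crys}}(E\times C)^A$, a contradiction.
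\end{proof}

\begin{proof}[Proof of Corollary \ref{ss}]
Suppose first that there is a dominant rational map $\PP^2\dashrightarrow X$. Then $X$ is uniruled, so every point lies on a rational curve. Take a dense open subset of $X$ inside the image of the locus where this map is defined and quasi-finite. A finite subset of it lifts to that locus, and the image of a rational plane curve through the lifts is the required curve.

By Theorem \ref{uni}, we may now assume that $p$ is odd and $\sigma=10$. Then $\NS(X)$ has an orthogonal direct summand $\Z f\oplus\Z f'$ with $f^2=f'^2=0$ and $f\cdot f'=p$; see \cite[\S2.1]{Zou}. Up to sign, each of $f$ and $f'$ can be moved into the nef cone by reflections in $(-2)$-classes, and it then defines a genus one fibration. These reflections act trivially on $\NS(X)^\vee/\NS(X)$, and $f/p\ne\pm f'/p$ in this group. So the two fibrations are distinct.

If one of them is quasi-elliptic, then $X$ is unirational, since the base is $\PP^1$. If one of them has supersingular geometric generic fiber, then $X$ is unirational by Theorem \ref{uni}. Otherwise both are elliptic and, by Lemma \ref{iso}, non-isotrivial. Then Theorem \ref{main} applies.
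\end{proof}

The second fibration was used twice: to construct independent multisections, and to let the fiber vary in the sieve. A natural next case of Bogomolov's question is therefore the following.

\begin{question}
Let $X$ be a K3 surface over $k$ with exactly one elliptic fibration, and let $E$ be a smooth fiber. Does every point of $E(k)$ lie on a rational multisection?
\end{question}

\end{document}
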